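\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\def\qed{{\hfill $\Box$ \bigskip}}
\def\NN{{\cal N}}
\def\FF{{\cal F}}
\def\EE{{\cal E}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\pf{\noindent{\bf Proof.} }

\begin{document}

\title{\Large \bf Harmonic Measure of Symmetric Markov Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Markov process can leave an open set either by a jump or continuously through the boundary. The first part of the exit distribution is given by the L\'evy system. In this paper we identify the second part for every symmetric Hunt process with a regular Dirichlet form. We prove an exact energy identity which shows that, for almost every level set of a continuous function of finite energy, the harmonic measure on the boundary is equivalent to a slice of the strongly local energy measure and has a square integrable density. As a consequence, we extend Dahlberg's theorem to all symmetric L\'evy processes in all bounded Lipschitz domains. In particular, such a process hits the boundary upon exiting if and only if it has a Gaussian component. We also show that Dahlberg's theorem holds on almost every sphere for symmetric elliptic operators with measurable coefficients. We give examples showing that the exceptional levels cannot be avoided.
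\end{abstract}

\section{Introduction}

Much of classical potential theory has by now been extended to Markov processes with jumps. Harnack inequalities and boundary Harnack principles are known for symmetric stable processes (\cite{B}), for truncated stable processes (\cite{KS}), for many isotropic unimodal L\'evy processes (\cite{GK}) and for large classes of processes in metric spaces (\cite{BKK} and \cite{CW}). All of these are statements about harmonic measure, that is, about the distribution of the point $X_{\tau_D}$ at which the process $X$ leaves an open set $D$.

By the formula of Ikeda and Watanabe \cite{IW}, the part of the harmonic measure produced by jumps is the integral of the jump kernel against the Green function. The formula says nothing about the paths which reach the boundary continuously. Two questions therefore come before any use of a Poisson kernel. Does the harmonic measure charge $\partial D$? If it does, which subsets of $\partial D$ does it charge?

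On the line, fluctuation theory gives the answer. A symmetric L\'evy process can pass a level continuously if and only if it has a Gaussian component (\cite{Mi}; see \cite{V} for the non-symmetric case). In higher dimensions the known results concern particular classes of processes. Bogdan \cite{B} showed that symmetric stable processes leave Lipschitz domains by a jump. Sztonyk \cite{Sz} extended this to L\'evy processes satisfying additional conditions, for instance rotation invariance. Rougher sets were treated in \cite{W} for stable processes and in \cite{BGPR} for unimodal processes. Kim and Song \cite{KS} rely on Sztonyk's theorem for the Poisson representation of truncated stable processes, and in general open sets they work with the jump part alone. The usual argument bounds from below the chance of jumping into $D^c$ from a point near $\partial D$. Such bounds are not available when the jump measure is singular, anisotropic and without scaling.

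For diffusions the second question is the subject of Dahlberg's theorem \cite{D}: in a Lipschitz domain, Brownian harmonic measure is equivalent to surface measure and has a square integrable density. Jerison and Kenig \cite{JK} proved this for symmetric divergence form operators whose coefficients are regular in a transversal direction. For general measurable coefficients it is false, even in a ball (\cite{CFK} and \cite{MM}). When jumps are added, sharp estimates are known for subordinate Brownian motions in $C^{1,1}$ open sets (\cite{KSV}). A version of Dahlberg's theorem for the fractional Laplacian in Lipschitz domains was obtained recently in \cite{CFR}.

In this paper we study both questions for an arbitrary symmetric Hunt process with a regular Dirichlet form $(\EE,\FF)$. Let $f\in\FF$ be nonnegative and continuous with compact support. Let $\tau_t$ be the exit time from $D_t=\{f>t\}$, and let $\Gamma(f)$ be the strongly local energy measure of $f$. Our main result, Theorem \ref{t:main}, says that for every bounded Borel function $\varphi$ the function
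$$
T\varphi(x)=\int_0^{f(x)}\E_x\left[e^{-\tau_t}\varphi(X_{\tau_t});\,X_{\tau_t}\in\partial D_t\right]dt
$$
belongs to $\FF$ and satisfies
\begin{equation}\label{e:intro}
\EE_1(T\varphi,T\varphi)=\int\varphi^2\,d\Gamma(f).
\end{equation}
The jumps affect both the process and the form on the left hand side, but they are absent from the right hand side. It follows that, for almost every $t$, the harmonic measure on $\partial D_t$ is equivalent to the slice of $\Gamma(f)$ at level $t$, with a square integrable density (Theorem \ref{t:level}). In particular, every symmetric pure jump process leaves almost every $D_t$ by a jump, and this property characterizes pure jump processes. Another special case is that the conclusion of Dahlberg's theorem holds on almost every sphere for every symmetric uniformly elliptic operator with measurable coefficients.

For L\'evy processes, translation invariance removes the exceptional levels. Consider any symmetric L\'evy process with Gaussian matrix $A$, possibly degenerate or zero, and any bounded Lipschitz domain, with normal $n$ and surface measure $\sigma$. We show that the harmonic measure on the boundary is equivalent to $(n\cdot An)\,\sigma$ and has a square integrable density (Theorem \ref{t:levy}). Nothing is assumed about the L\'evy measure. We also bound the probability of landing near the boundary, and we treat the cone points of arbitrary open sets.

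Since the processes here need not have transition densities, harmonic measure is averaged over the starting point. When there are transition densities, the statements about absolute continuity and about exit by a jump hold for every starting point. Symmetry is essential, and we prove nothing about non-symmetric processes.

Our strategy is as follows. First, we cut $f$ into thin layers and project them onto the mutually orthogonal differences of the Dirichlet spaces of the sets $D_t$. A thin layer carries almost no jump energy, and this gives the upper bound in (\ref{e:intro}). Then we obtain the lower bound from the fact that the process can only overshoot a level, which acts as a Hopf lemma. Finally we apply the identity to translates of a Lipschitz graph. The idea behind the first step goes back to Hadamard's variational formula. The closest precursor of (\ref{e:intro}) known to us is the isometry found by Hedenmalm and Nieminen \cite{HN} for Brownian motion in a smoothly growing family of planar domains. For L\'evy processes on the line, the corresponding identity follows from the Wiener--Hopf factorization. Comparing the energies of translated Lipschitz domains is also the idea behind the regularity theorems of \cite{Sa} and \cite{BN}.

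We write $a\wedge b$ for the minimum and $a^+$ for the positive part. The letter $c$ stands for a positive constant which need not be the same at each occurrence. An event involving $X_\tau$ is understood to include the condition $\tau<\infty$.

\section{Symmetric Markov Processes and Energy Measures}

Let $M$ be a locally compact separable metric space and $m$ a Radon measure with full support. Let $(\EE,\FF)$ be a regular symmetric Dirichlet form on $L^2(M,m)$ and $X=(X_r,\P_x)$ its Hunt process. Our references for these notions are \cite{FOT} and \cite{CF}. Functions in $\FF$ are always taken quasi continuous, and all functions vanish at the cemetery $\dagger$. We write $(u,v)$ for the inner product of $L^2(M,m)$, and
$$
\la u,v\ra:=\EE_1(u,v)=\EE(u,v)+(u,v),\qquad \|u\|:=\la u,u\ra^{1/2}.
$$
The $1$-resolvent $G_1$ satisfies $\la G_1g,u\ra=(g,u)$ and $\|G_1g\|\le\|g\|_{L^2(m)}$.

Put $\delta u(x,y):=u(x)-u(y)$. The Beurling--Deny formula can be written as
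\begin{equation}\label{e:BD}
\la u,v\ra=\Gamma(u,v)(M)+\NN(u,v),\qquad
\NN(u,v):=\int_{M\times(M\cup\{\dagger\})}\delta u\,\delta v\,dN.
\end{equation}
Here $N$ consists of the jumping measure, together with the killing measure and $m$ regarded as jumps to $\dagger$. The finite signed measure $\Gamma(u,v)$ is one half of the strongly local energy measure $\mu^c_{\la u,v\ra}$. It is symmetric and bilinear, and $\Gamma(u):=\Gamma(u,u)\ge0$, so the Cauchy--Schwarz inequality applies to it. Sets of zero capacity are negligible for both terms in (\ref{e:BD}). We abbreviate $\NN(u,u)$ to $\NN(u)$, and we say that $X$ is a pure jump process if $\Gamma\equiv0$.

We need two facts about $\Gamma$, for which see \cite[Section 3.2]{FOT} and \cite[Section 4.3]{CF}. The first is the Leibniz rule
$$
\Gamma(uv,w)=u\,\Gamma(v,w)+v\,\Gamma(u,w),\qquad u,v,w\in\FF,\quad u,v\mbox{ bounded}.
$$
The second is that, for $u\in\FF$, the image of $\Gamma(u)$ under $u$ is absolutely continuous with respect to Lebesgue measure (\cite[Theorem 4.3.8]{CF}; truncate if $u$ is unbounded). In particular $\Gamma(u)$ does not charge level sets of $u$. Hence
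\begin{equation}\label{e:loc}
\Gamma(u,w)=\Gamma(v,w)\ \mbox{ on every Borel set on which $u-v$ is q.e.\ constant}.
\end{equation}

For an open set $D$, let $\tau_D:=\inf\{r\ge0:X_r\notin D\}$. The harmonic measure of $D$ is
$$
\omega_D(B):=\int_D\P_x(X_{\tau_D}\in B)\,m(dx).
$$

\begin{lemma}\label{l:basic}
{\rm (i)} If $b:=\sup_{x\in D}\E_x\tau_D<\infty$, then for every Borel set $B$,
$$
\omega_D(B)\le(1+b)\int_D\E_x\left[e^{-\tau_D};\,X_{\tau_D}\in B\right]m(dx).
$$
{\rm (ii)} Let $x\in D$. If $\P_x(X_r\in\cdot)\ll m$ on $M$ for every $r>0$, then $\P_x(X_{\tau_D}\in\cdot)\ll\omega_D$.
\end{lemma}

\pf (i) Let $h(x):=\E_x[e^{-\tau_D};X_{\tau_D}\in B]$ and let $G_D$ be the Green operator of $D$. Since $1=e^{-\tau_D}+\int_0^{\tau_D}e^{-(\tau_D-r)}dr$, the Markov property gives $\P_x(X_{\tau_D}\in B)=h(x)+G_Dh(x)$. By symmetry, $\int_DG_Dh\,dm=\int_Dh\,G_D1\,dm\le b\int_Dh\,dm$.

(ii) If $\omega_D(B)=0$, the Markov property at time $r$ gives $\P_x(X_{\tau_D}\in B,\tau_D>r)=0$. Now let $r\downarrow0$. \qed

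From now until the end of Section 4 we fix a nonnegative $f\in\FF\cap C_c(M)$. For $t\ge0$ put
$$
\gamma:=\Gamma(f),\qquad D_t:=\{f>t\},\qquad\tau_t:=\tau_{D_t},\qquad
\FF_t:=\{u\in\FF:u=0\mbox{ q.e.\ on }D_t^c\}.
$$
Let $P_t$ be the orthogonal projection of $(\FF,\la\cdot,\cdot\ra)$ onto $\FF_t$. These subspaces decrease, so $P_tP_{t'}=P_{\max(t,t')}$. By \cite[Theorem 4.3.1]{FOT},
\begin{equation}\label{e:proj}
P_tu=u-H_tu\quad\mbox{q.e.},\qquad\mbox{where }H_tu(x):=\E_x\left[e^{-\tau_t}u(X_{\tau_t})\right].
\end{equation}
Note that $H_tu=u$ on $D_t^c$, and that $f(X_{\tau_t})\le t$ by right continuity.

Consider a path and a level $0<t<f(X_0)$ with $\tau_t<\infty$. If the path is continuous at $\tau_t$, then $X_{\tau_t}\in\partial D_t\subset\{f=t\}$. If it jumps at $\tau_t$ and $f(X_{\tau_t})=t$, then $t$ is one of the countably many values taken by $f(X)$ at jump times. So, along each path,
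\begin{equation}\label{e:count}
X_{\tau_t}\in\partial D_t\iff f(X_{\tau_t})=t,\qquad\mbox{for all but countably many }t\in(0,f(X_0)).
\end{equation}
For a bounded Borel function $\varphi$ we define
$$
T\varphi(x):=\int_0^{f(x)}\E_x\left[e^{-\tau_t}\varphi(X_{\tau_t});\,X_{\tau_t}\in\partial D_t\right]dt.
$$
Since $\tau_t$ is monotone in $t$, there is no difficulty with measurability. The function $T\varphi$ is bounded and vanishes outside the relatively compact set $D_0$.

\section{An Energy Identity for Exit Distributions}

In this section we prove (\ref{e:intro}). In the next three lemmas $\varphi$ is a fixed nonnegative function in $\FF\cap C_c(M)$, and
$$
a:=\int\varphi^2\,d\gamma.
$$
For $\eps\in(0,1)$ and $s\in[0,\eps)$, let $t_j:=s+j\eps$ and
$$
S_j:=\{t_j<f<t_{j+1}\},\qquad\eta_j:=(f-t_j)^+\wedge\eps,\qquad Q_j:=P_{t_j}-P_{t_{j+1}}.
$$
The index runs over those $j\ge0$ with $t_j<\|f\|_\infty$, and there are at most $1+\|f\|_\infty/\eps$ of them. The $Q_j$ are projections onto mutually orthogonal subspaces. We have $\eta_j\in\FF_{t_j}$, and $\Gamma(\eta_j,w)=1_{S_j}\Gamma(f,w)$ by (\ref{e:loc}). The $\eta_j$ are nondecreasing functions of $f$ with sum $(f-s)^+$, so $\sum_j|\delta\eta_j|\le|\delta f|$. Therefore
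\begin{equation}\label{e:layers}
\sum_j(\delta\eta_j)^2\le|\delta f|\,(\eps\wedge|\delta f|)\qquad\mbox{and}\qquad\sum_j\|\eta_j\|^2\le\|f\|^2.
\end{equation}

\begin{lemma}\label{l:energy}
As $\eps\to0$, uniformly in $s$,
$$
\sum_j\NN(\varphi\eta_j)\to0,\qquad\sum_j\int\eta_j^2\,d\Gamma(\varphi)\to0,\qquad
\sum_j\|\varphi\eta_j\|^2\to a,\qquad\max_j\|\varphi\eta_j\|\to0.
$$
\end{lemma}

\pf We have $|\delta(\varphi\eta_j)|\le\|\varphi\|_\infty|\delta\eta_j|+\eps|\delta\varphi|$. By (\ref{e:layers}),
$$
\sum_j\NN(\varphi\eta_j)\le2\|\varphi\|_\infty^2\int|\delta f|\,(\eps\wedge|\delta f|)\,dN+2\eps(\eps+\|f\|_\infty)\,\NN(\varphi),
$$
which tends to zero by dominated convergence. The second sum is at most $\eps(\eps+\|f\|_\infty)\|\varphi\|^2$. By the Leibniz rule,
$$
\Gamma(\varphi\eta_j)=\varphi^21_{S_j}\,\gamma+2\varphi\eta_j1_{S_j}\,\Gamma(\varphi,f)+\eta_j^2\,\Gamma(\varphi).
$$
The middle terms have total variation at most $2\eps\|\varphi\|_\infty\|\varphi\|\,\|f\|$ in all. The image of $\gamma$ under $f$ is a finite measure without atoms. Hence $\sum_j\int_{S_j}\varphi^2d\gamma=\int_{\{f>s\}}\varphi^2d\gamma\to a$ and $\max_j\gamma(S_j)\to0$. This gives the last two limits. \qed

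Since $\varphi\eta_j\in\FF_{t_j}$, it follows from (\ref{e:proj}) that $Q_j(\varphi\eta_j)=H_{t_{j+1}}(\varphi\eta_j)$. We put
$$
Z_{\eps,s}:=\sum_jQ_j(\varphi\eta_j)=\sum_jH_{t_{j+1}}(\varphi\eta_j).
$$
By orthogonality and Lemma \ref{l:energy},
\begin{equation}\label{e:Z}
\limsup_{\eps\to0}\,\sup_s\|Z_{\eps,s}\|^2\le a.
\end{equation}

\begin{lemma}\label{l:limit}
Let ${\cal K}$ be a bounded closed convex subset of $\FF$. If ${\cal K}$ contains $Z_{\eps,s}$ for all small $\eps$ and all $s\in[0,\eps)$, then $T\varphi\in{\cal K}$.
\end{lemma}

\pf The set ${\cal K}$ is weakly compact in $\FF$, so it is closed in $L^2(M,m)$. By the Hahn--Banach theorem it contains, for small $\eps$, the average
$$
\frac1\eps\int_0^\eps Z_{\eps,s}(x)\,ds=\int_\eps^\infty H_t(\varphi\,\psi_{t,\eps})(x)\,dt,\qquad
\psi_{t,\eps}:=\frac{(f-t+\eps)^+}{\eps}\wedge1.
$$
For $t\ge f(x)$ the integrand equals $\varphi(x)\psi_{t,\eps}(x)$, so these $t$ contribute at most $\eps\|\varphi\|_\infty$. For $0<t<f(x)$ we have $f(X_{\tau_t})\le t$, so $\psi_{t,\eps}(X_{\tau_t})$ tends to the indicator of $\{f(X_{\tau_t})=t\}$. By (\ref{e:count}), the averages converge pointwise to $T\varphi$. They are uniformly bounded and vanish outside $D_0$, so they also converge in $L^2(M,m)$. \qed

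The next lemma is the key to the lower bound. It says that a function which vanishes at the bottom of a thin layer and is nonnegative inside it has, on average, a nonnegative derivative across the layer.

\begin{lemma}\label{l:sign}
For all $K,\beta>0$ there is $\eps_0>0$ with the following property. Let $\eps<\eps_0$ and $s\in[0,\eps)$. If $\rho_j\in\FF_{t_j}$ satisfy $\sum_j\|\rho_j\|^2\le K$ and $\rho_j\ge0$ q.e.\ on $S_j$, then
$$
\sum_j\la\rho_j,\varphi\eta_j\ra\ge-\beta.
$$
\end{lemma}

\pf By (\ref{e:BD}) and the Leibniz rule,
$$
\la\rho_j,\varphi\eta_j\ra=\NN(\rho_j,\varphi\eta_j)+\int\eta_j\,d\Gamma(\rho_j,\varphi)+\int_{S_j}\varphi\,d\Gamma(\rho_j,f).
$$
By the Cauchy--Schwarz inequality and Lemma \ref{l:energy}, the sums over $j$ of the first two terms tend to zero as $\eps\to0$, uniformly in $s$ and $(\rho_j)$.

To treat the third term, fix $L>0$ and let
$$
\theta_j:=(\rho_j^++L\eta_j)\wedge(L\eps)-L\eta_j.
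$$
Then $\theta_j\in\FF$, $0\le\theta_j\le L\eps$ and $\|\theta_j\|\le\|\rho_j\|+2L\|\eta_j\|$. On $\{f\le t_j\}$ we have $\rho_j=\eta_j=0$ q.e., and on $\{f\ge t_{j+1}\}$ we have $\eta_j=\eps$. So $\theta_j=0$ q.e.\ outside $S_j$.

Let $B_j:=S_j\cap\{\rho_j+L\eta_j\ge L\eps\}$. On $S_j\setminus B_j$ we have $\theta_j=\rho_j$ q.e., and on $B_j$ the function $\theta_j+Lf$ is constant. Thus (\ref{e:loc}) gives
$$
1_{S_j}\Gamma(\rho_j,f)-\Gamma(\theta_j,f)=1_{B_j}\big(\Gamma(\rho_j,f)+L\,\Gamma(f)\big)\ge-\frac1{4L}\,\Gamma(\rho_j),
$$
where the inequality holds because $\Gamma(\rho_j+2Lf)\ge0$. With $\Theta:=\sum_j\theta_j$ we obtain
\begin{equation}\label{e:theta}
\sum_j\int_{S_j}\varphi\,d\Gamma(\rho_j,f)\ge\int\varphi\,d\Gamma(\Theta,f)-\frac{K\|\varphi\|_\infty}{4L}.
\end{equation}

The sets $S_j$ are disjoint. Hence $\Gamma(\Theta)=\sum_j\Gamma(\theta_j)$, and for each pair of points at most two of the $\delta\theta_j$ are nonzero. Using (\ref{e:layers}), we get
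$$
\|\Theta\|^2\le2\sum_j\|\theta_j\|^2\le4K+16L^2\|f\|^2,\qquad0\le\Theta\le L\eps\,1_{D_0}.
$$
A sequence which is bounded in $\FF$ and tends to zero in $L^2(M,m)$ tends weakly to zero in $\FF$. Also, $u\mapsto\int\varphi\,d\Gamma(u,f)$ is a bounded linear functional on $\FF$. So, for fixed $L$, the integral on the right hand side of (\ref{e:theta}) tends to zero as $\eps\to0$, uniformly in $s$ and $(\rho_j)$. To finish, choose $L$ so that $K\|\varphi\|_\infty/(4L)<\beta/2$, and then choose $\eps_0$. \qed

We can now prove the main result of the paper.

\begin{thm}\label{t:main}
Let $(\EE,\FF)$ be a regular symmetric Dirichlet form and let $f\in\FF\cap C_c(M)$ be nonnegative. For every bounded Borel function $\varphi$, the function $T\varphi$ agrees $m$-a.e.\ with an element of $\FF$, and
$$
\EE_1(T\varphi,T\varphi)=\int\varphi^2\,d\Gamma(f).
$$
\end{thm}

\pf First let $\varphi\in\FF\cap C_c(M)$ be nonnegative. By (\ref{e:Z}) and Lemma \ref{l:limit}, applied to balls of $\FF$, we have $T\varphi\in\FF$ and $\|T\varphi\|^2\le a$.

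For the reverse inequality we compare two partitions. Fix $\lambda\in(0,1)$ and let
$$
\zeta_i:=(f-i\lambda)^+\wedge\lambda,\qquad v:=Z_{\lambda,0}=\sum_i(P_{i\lambda}-P_{(i+1)\lambda})(\varphi\zeta_i).
$$
Let $\eps<\lambda$ and $s\in[0,\eps)$. Call $j$ good if $[t_j,t_{j+1}]\subset[i\lambda,(i+1)\lambda]$ for some $i$, and bad otherwise. There are at most $2+\|f\|_\infty/\lambda$ bad indices.

For a good $j$ put $c_j:=t_j-i\lambda\in[0,\lambda]$ and $h_j:=\varphi\zeta_i-c_j\varphi$. Since $Q_jv=Q_j(\varphi\zeta_i)$, we have
$$
Q_jv-c_jQ_j\varphi=Q_jh_j.
$$
The function $h_j$ is nonpositive on $\{f\le t_j\}$, so $H_{t_j}h_j\le0$. On $S_j$ we have $P_{t_{j+1}}h_j=0$ q.e.\ and $h_j=\varphi\eta_j$. Therefore, by (\ref{e:proj}),
$$
Q_jh_j=h_j-H_{t_j}h_j\ge\varphi\eta_j\qquad\mbox{q.e.\ on }S_j.
$$
Define $\rho_j:=Q_jv-c_jQ_j\varphi-\varphi\eta_j$ for good $j$ and $\rho_j:=0$ for bad $j$. Then $\rho_j\in\FF_{t_j}$ and $\rho_j\ge0$ q.e.\ on $S_j$. For small $\eps$, orthogonality and Lemma \ref{l:energy} give
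$$
\sum_j\|\rho_j\|^2\le3\left(\|v\|^2+\|\varphi\|^2+a+1\right).
$$
Now
\begin{eqnarray*}
\la v,Z_{\eps,s}\ra&=&\sum_j\la Q_jv,\varphi\eta_j\ra\\
&=&\sum_{j\ \rm good}\|\varphi\eta_j\|^2+\sum_j\la\rho_j,\varphi\eta_j\ra
+\sum_{j\ \rm good}c_j\la Q_j\varphi,\varphi\eta_j\ra+\sum_{j\ \rm bad}\la Q_jv,\varphi\eta_j\ra.
\end{eqnarray*}
Let $\eps\to0$. Since the number of bad indices stays bounded, Lemma \ref{l:energy} shows that the first sum tends to $a$ and the last one to $0$. The second sum has nonnegative lower limit by Lemma \ref{l:sign}. The third sum is at most $\lambda\|\varphi\|(\sum_j\|\varphi\eta_j\|^2)^{1/2}$ in absolute value. All these estimates are uniform in $s$, so
$$
\liminf_{\eps\to0}\,\inf_s\la v,Z_{\eps,s}\ra\ge a-\lambda\|\varphi\|\sqrt a.
$$
Applying Lemma \ref{l:limit} to intersections of a ball with half-spaces, we get
$$
\|Z_{\lambda,0}\|\,\|T\varphi\|\ge\la v,T\varphi\ra\ge a-\lambda\|\varphi\|\sqrt a.
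$$
Letting $\lambda\to0$ and using (\ref{e:Z}), we conclude that $\|T\varphi\|^2\ge a$.

By polarization, $\la T\varphi,T\chi\ra=\int\varphi\chi\,d\gamma$ for nonnegative $\varphi,\chi\in\FF\cap C_c(M)$. By linearity this holds for all $\varphi,\chi\in\FF\cap C_c(M)$. That space is uniformly dense in $C_c(M)$, hence dense in $L^2(\gamma)$, so $T$ extends from it to an isometry $\widetilde T:L^2(\gamma)\to\FF$. The bounded Borel functions $\varphi$ with $T\varphi=\widetilde T\varphi$ $m$-a.e.\ form a vector space which is closed under bounded pointwise convergence. It contains $C_c(M)$, and therefore all bounded Borel functions. \qed

\section{Harmonic Measure of Level Sets}

Since the image of $\gamma$ under $f$ is absolutely continuous, $\gamma$ has a disintegration
$$
\Gamma(f)=\int_0^\infty\sigma_t\,dt,
$$
where $\sigma_t$ is a finite measure carried by $\{f=t\}$. The measure $\sigma_t$ plays the role of surface measure. For a nonnegative $g\in L^2(M,m)$ let
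$$
\omega_t^g(B):=\int_{D_t}g(x)\,\E_x\left[e^{-\tau_t};\,X_{\tau_t}\in B\right]m(dx).
$$
If $g>0$ on $D_0$, then $\omega_t^g$ has the same null sets as $\omega_{D_t}$.

\begin{thm}\label{t:level}
For every nonnegative $g\in L^2(M,m)$ there is a Borel function $k\ge0$ such that
$$
\omega_t^g=k\,\sigma_t\ \mbox{ on }\partial D_t\ \mbox{ for a.e. }t>0,\qquad
\int_0^\infty\!\!\int k^2\,d\sigma_t\,dt\le\int g^2\,dm.
$$
If $g>0$ on $D_0$, then $k>0$ $\gamma$-a.e. In particular, for a.e.\ $t>0$ the restriction of $\omega_{D_t}$ to $\partial D_t$ and the measure $\sigma_t$ are mutually absolutely continuous.
\end{thm}

\pf By Fubini's theorem and Theorem \ref{t:main}, for every bounded Borel $\varphi$,
\begin{equation}\label{e:dual}
\int_0^\infty\!\!\int_{\partial D_t}\varphi\,d\omega_t^g\,dt=(g,T\varphi)=\la G_1g,T\varphi\ra\le\|g\|_{L^2(m)}\|\varphi\|_{L^2(\gamma)}.
\end{equation}
So the left hand side equals $\int\varphi k\,d\gamma$ for some $k\ge0$ with $\|k\|_{L^2(\gamma)}\le\|g\|_{L^2(m)}$. Replace $\varphi$ by $1_I(f)\varphi$, where $I$ is an interval, and let $\varphi$ run through a countable family which determines finite measures. This shows that for a.e.\ $t$ the restriction of $\omega^g_t$ to $\partial D_t$ is $k\sigma_t$.

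Suppose that $g>0$ on $D_0$, and let $B:=\{k=0\}$. Then $(g,T1_B)=0$, so $T1_B=0$ $m$-a.e. By Theorem \ref{t:main}, $\gamma(B)=0$. \qed

\begin{corollary}\label{c:jump}
The process $X$ is a pure jump process if and only if, for every nonnegative $f\in\FF\cap C_c(M)$, we have $\omega_{D_t}(\partial D_t)=0$ for a.e.\ $t>0$.
\end{corollary}

\pf By Theorem \ref{t:level}, the condition says that $\Gamma(f)=0$ for all such $f$. These functions span a dense subspace of $\FF$. \qed

Thus, whenever the functions $(R-{\rm dist}(x_0,\cdot))^+$ belong to $\FF\cap C_c(M)$, a symmetric pure jump process leaves almost every ball centered at $x_0$ by a jump. The formula of Ikeda and Watanabe then gives the whole exit distribution in $M$. At the other extreme we have the following.

\begin{corollary}\label{c:ell}
Let ${\cal L}={\rm div}(a(x)\nabla)$ in $\R^d$, where $a(x)$ is symmetric, measurable, bounded and uniformly elliptic. Let $x_0\in\R^d$. Then for a.e.\ $r>0$ the ${\cal L}$-harmonic measure of $B(x_0,r)$, with any pole, is equivalent to surface measure and has a square integrable density.
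\end{corollary}

\pf Take $f(x)=(R-|x-x_0|)^+$ and $g=1_{D_0}$. Then $\gamma=\nabla f\cdot a\nabla f\,dx$, so $\sigma_t$ is comparable to the surface measure of $\partial B(x_0,R-t)$. Theorem \ref{t:level} and Lemma \ref{l:basic}(i) prove the assertion for $\omega_D$, where $D=B(x_0,r)$ and $r<R$ lies outside a null set. The function $x\mapsto\P_x(X_{\tau_D}\in B)$ is a nonnegative solution in $D$. By Moser's Harnack inequality it is at most $c(x)\,\omega_D(B)$, and it vanishes identically if it vanishes at one point. \qed

The orthogonality used in Section 3 also controls exits near the boundary.

\begin{prop}\label{p:over}
For every nonnegative $g\in L^2(M,m)$ and every $\eps\in(0,\frac12)$,
$$
\int_{2\eps}^\infty\omega_t^g(\{t-\eps\le f\le t\})\,dt\le8\,\|g\|_{L^2(m)}\left(\gamma(M)+\int(|\delta f|\wedge\eps)^2\,dN\right)^{1/2}.
$$
\end{prop}

\pf Use the levels $t_j=s+2j\eps$ with $s\in[0,2\eps)$, and the corresponding projections $Q_j$. Let $\psi_j:=(2\eps-|f-t_{j+1}|)^+\in\FF_{t_j}$. Then $Q_j\psi_j=H_{t_{j+1}}\psi_j\ge0$, and $\psi_j\ge\eps$ on $\{t_{j+1}-\eps\le f\le t_{j+1}\}$. Hence
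$$
\eps\sum_j\omega^g_{t_{j+1}}(\{t_{j+1}-\eps\le f\le t_{j+1}\})\le\Big\la G_1g,\sum_jQ_j\psi_j\Big\ra
\le\|g\|_{L^2(m)}\Big(\sum_j\|\psi_j\|^2\Big)^{1/2}.
$$
At each point at most two of the $\psi_j$ are nonzero, and $|\delta\psi_j|\le|\delta f|\wedge2\eps$. So
$$
\sum_j\|\psi_j\|^2\le2\gamma(M)+16\int(|\delta f|\wedge\eps)^2dN.
$$
Integrating over $s\in[0,2\eps)$ gives the result. \qed

\section{Harmonic Measure for Symmetric L\'evy Processes}

In this section $d\ge2$, $m$ is Lebesgue measure, and $X$ is a non-constant symmetric L\'evy process in $\R^d$ with characteristic exponent
$$
\Psi(\xi)=\xi\cdot A\xi+\int(1-\cos(\xi\cdot z))\,\nu(dz).
$$
Here $A$ is any symmetric nonnegative definite matrix and $\nu$ is any symmetric L\'evy measure. Lipschitz functions $u$ with compact support belong to $\FF$, and for them
$$
\Gamma(u)=\nabla u\cdot A\nabla u\,dx,\qquad
\NN(u)=\frac12\int\!\!\int(u(x+z)-u(x))^2\,\nu(dz)\,dx+\int u^2\,dx.
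$$
For bounded $D$ we have $\sup_x\E_x\tau_D<\infty$. Let $\sigma$ be the $(d-1)$-dimensional Hausdorff measure. A set covered by countably many Lipschitz graphs has a unit normal $n$, defined $\sigma$-a.e.\ up to sign. On such a set we put
$$
\sigma_A:=(n\cdot An)\,\sigma.
$$
We also write
$$
\Phi(\eps):=\left(\|A\|+\int(|z|\wedge\eps)^2\,\nu(dz)\right)^{1/2},
$$
and we note that $\Phi(\eps)\ge\eps\Phi(1)$ for $\eps\le1$.

If $B$ is a Lebesgue null set, then by the L\'evy system formula
\begin{equation}\label{e:nojump}
\int_{\R^d}\P_x(X\mbox{ has a jump which ends in }B)\,dx=0.
\end{equation}
This implies that the null sets of harmonic measure on the boundary are determined locally.

\begin{lemma}\label{l:local}
Let $U,V,W$ be open sets with $U\cap W\subset V$. Let $B\subset W\cap\partial U\cap\partial V$ be a Borel set of Lebesgue measure zero. If $\omega_V(B)=0$, then $\omega_U(B)=0$.
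\end{lemma}

\pf By (\ref{e:nojump}) we need only consider paths which start in $U$, are continuous at $\tau_U$, and satisfy $X_{\tau_U}\in B$. Such a path stays in $U\cap W\subset V$ during $[q,\tau_U)$ for some rational $q<\tau_U$. So the path restarted at time $q$ leaves $V$ at a point of $B$. Lebesgue measure is invariant for $X$, and the Markov property gives $\omega_U(B)\le\sum_q\omega_V(B)=0$. \qed

We write points as $x=(\tilde x,x_d)$. Given a function $\chi:\R^{d-1}\to\R$ with Lipschitz constant $\Lambda$, let $\ell(x):=x_d-\chi(\tilde x)$.

\begin{prop}\label{p:graph}
Let $D$ be a bounded open set and $Q\in\partial D$. Suppose that, for some $R\in(0,1]$ and in some orthonormal coordinates,
\begin{equation}\label{e:graph}
D\cap B(Q,R)=\{\ell>0\}\cap B(Q,R).
\end{equation}
Then on $\Delta:=\partial D\cap B(Q,R/4)$ we have $\omega_D=k\,\sigma_A$, where $k\in L^2(\sigma_A)$ and $k>0$ $\sigma_A$-a.e. Moreover, there is $c=c(D,R,\Lambda,X)$ such that
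$$
\omega_D\big(B(Q,R/4)\cap\{-\eps\le\ell\le0\}\big)\le c\,\Phi(\eps),\qquad0<\eps<R/16.
$$
\end{prop}

\pf We may assume that $Q=0$. Let $e:=(\tilde0,1)$. Choose $R'\ge(2+\Lambda)R$ with $D\subset B(0,R'-R)$, and let
$$
f(x):=\max\{\ell(x),\,|x|-R/2,\,0\}\wedge(R'-|x|)^+,\qquad g:=1_{D_0}.
$$
Then $f$ is Lipschitz with compact support, and $f=\ell^+$ on $B(0,R/2)$.

Let $0<t<R/4$ and $y\in D$. If $|y|<R$, then $\ell(y+te)>t$. If $|y|\ge R$, then $|y+te|-R/2>t$. In both cases $R'-|y+te|>t$. Hence $D+te\subset D_t$, and these two sets agree in $B(0,R/2)$. If the process leaves $D+te$ at a point outside $D_t$, then it leaves $D_t$ at the same time. By translation invariance and Lemma \ref{l:basic}(i),
\begin{equation}\label{e:shift}
\omega_D(B)\le c\,\omega_t^g(B+te),\qquad B\subset B(0,R/4)\setminus D,\quad0<t<R/4.
\end{equation}

For a bounded Borel function $\varphi\ge0$ on $\Delta$, define $\varphi^*(z+te):=\varphi(z)$ for $z\in\Delta$ and $0<t<R/4$, and $\varphi^*:=0$ elsewhere. On the graph, $n=\nabla\ell/|\nabla\ell|$ and $d\sigma=|\nabla\ell|\,d\tilde x$. Therefore
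\begin{equation}\label{e:star}
\int(\varphi^*)^2\,d\gamma=\frac R4\int_\Delta\varphi^2\,|\nabla\ell|\,d\sigma_A,\qquad1\le|\nabla\ell|\le1+\Lambda.
\end{equation}
Integrating (\ref{e:shift}) over $t$ and using (\ref{e:dual}) and (\ref{e:star}), we get
$$
\int_\Delta\varphi\,d\omega_D\le c\int_0^\infty\!\!\int_{\partial D_t}\varphi^*\,d\omega_t^g\,dt\le c\left(\int_\Delta\varphi^2\,d\sigma_A\right)^{1/2}.
$$
So $\omega_D=k\sigma_A$ on $\Delta$ for some $k\in L^2(\sigma_A)$.

Suppose that $B\subset\Delta$ and $\omega_D(B)=0$. Then $\omega_{D+te}(B+te)=0$. By Lemma \ref{l:local} with $W=B(0,R/2)$, we also have $\omega_{D_t}(B+te)=0$ for $0<t<R/4$. This means that $T((1_B)^*)=0$ a.e. By Theorem \ref{t:main} and (\ref{e:star}), $\sigma_A(B)=0$. Hence $k>0$ $\sigma_A$-a.e.

Finally, let $B:=B(0,R/4)\cap\{-\eps\le\ell\le0\}$ with $\eps<R/16$. For $R/8<t<R/4$ we have $t>2\eps$ and $B+te\subset\{t-\eps\le f\le t\}$. Since $f$ is Lipschitz with compact support,
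$$
\gamma(\R^d)+\int(|\delta f|\wedge\eps)^2\,dN\le c\,(\Phi(\eps)^2+\eps^2)\le c\,\Phi(\eps)^2.
$$
The last assertion follows by integrating (\ref{e:shift}) over these $t$ and applying Proposition \ref{p:over}. \qed

A bounded domain is Lipschitz if (\ref{e:graph}) holds at each of its boundary points. The next theorem is the main result of this section. For Brownian motion, its first part is Dahlberg's theorem.

\begin{thm}\label{t:levy}
Let $X$ be a non-constant symmetric L\'evy process in $\R^d$ with Gaussian matrix $A$, and let $D$ be a bounded Lipschitz domain. Then
$$
\omega_D=k\,(n\cdot An)\,\sigma\quad\mbox{on }\partial D,\qquad\mbox{where }\ k>0\ \mbox{ and }\int_{\partial D}k^2\,(n\cdot An)\,d\sigma<\infty.
$$
Moreover, there is $c=c(D,X)$ such that
\begin{equation}\label{e:over}
\omega_D(\{y:{\rm dist}(y,\partial D)\le\eps\})\le c\,\Phi(\eps),\qquad0<\eps<1.
\end{equation}
\end{thm}

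\pf Cover $\partial D$ by finitely many of the balls $B(Q,R/4)$ in Proposition \ref{p:graph}. This gives the first assertion. For small $\eps$, a point $y\notin D$ with ${\rm dist}(y,\partial D)\le\eps$ lies in one of these balls and satisfies $-(1+\Lambda)\eps\le\ell(y)\le0$ there. Since $\Phi((1+\Lambda)\eps)\le(1+\Lambda)\Phi(\eps)$, we get (\ref{e:over}) for small $\eps$. For the remaining $\eps$ it holds because $\omega_D$ is finite. \qed

For symmetric and truncated $\alpha$-stable processes, $\Phi(\eps)$ is comparable to $\eps^{1-\alpha/2}$. The explicit Poisson kernel of the stable process in a ball shows that (\ref{e:over}) is then of the right order.

As in the Brownian case, one can pass from Lipschitz domains to cone points. Let ${\cal C}_{\rm ext}$ be the set of $z\in\partial D$ which are the vertex of an open truncated circular cone contained in $D^c$. Define ${\cal C}_{\rm int}$ in the same way with cones contained in $D$.

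\begin{thm}\label{t:cone}
Let $D$ be any open subset of $\R^d$. The sets ${\cal C}_{\rm ext}$ and ${\cal C}_{\rm int}$ are covered by countably many Lipschitz graphs, and
$$
\omega_D\ll\sigma_A\ \mbox{ on }{\cal C}_{\rm ext},\qquad\sigma_A\ll\omega_D\ \mbox{ on }{\cal C}_{\rm int}.
$$
\end{thm}

\pf The set ${\cal C}_{\rm ext}$ is a countable union of sets of the form
$$
E=\{z\in\partial D:z+C\subset D^c\}\cap B(Q,h/8),\qquad C=\{y:y_d<-\Lambda|\tilde y|,\ |y|<h\},
$$
in suitable coordinates, with $Q\in E$ and $h\le1$. Put
$$
\chi(\tilde x):=\sup_{z\in E}\,(z_d-\Lambda|\tilde x-\tilde z|),\qquad V:=\{\ell>0\}\cap B(Q,h/2).
$$
A point of $B(Q,h/2)$ strictly below the graph of $\chi$ lies in some $z+C$, hence outside $D$. As $D$ is open, $D\cap B(Q,h/2)\subset V$. Each $z\in E$ lies in $\overline D$ and satisfies $z_d\le\chi(\tilde z)$, so it lies on the graph. If $B\subset E$ and $\sigma_A(B)=0$, then $\omega_V(B)=0$ by Proposition \ref{p:graph}, and $\omega_D(B)=0$ by Lemma \ref{l:local}.

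For ${\cal C}_{\rm int}$ we use the condition $z-C\subset D$ and the function $\chi(\tilde x):=\inf_{z\in E}(z_d+\Lambda|\tilde x-\tilde z|)$. Now $V\subset D$, and $E$ again lies on the graph. If $B\subset E$ and $\omega_D(B)=0$, then $\omega_V(B)=0$ by Lemma \ref{l:local}, and $\sigma_A(B)=0$ by Proposition \ref{p:graph}. \qed

Recall that a bounded Borel function $u$ on $\R^d$ is harmonic in $D$ if $u(x)=\E_x[u(X_{\tau_U})]$ for all $x\in U$ and all open $U$ with compact closure in $D$. The following corollary contains the multidimensional form of Millar's theorem for symmetric processes.

\begin{corollary}\label{c:millar}
Let $D$ be a bounded open set.

\noindent{\rm (i)} Suppose that $A=0$ and that $D$ has an exterior cone at every boundary point. Then for a.e.\ $x\in D$ we have $\P_x(X_{\tau_D}\in\partial D)=0$ and
$$
\P_x(X_{\tau_D}\in B)=\E_x\int_0^{\tau_D}\nu(B-X_r)\,dr,\qquad B\subset D^c,
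$$
and every bounded function $u$ harmonic in $D$ satisfies $u(x)=\E_x[u(X_{\tau_D})]$. If $X_r$ has a density for every $r>0$, all this holds for every $x\in D$.

\noindent{\rm (ii)} Suppose that $A\ne0$ and that $D$ is a Lipschitz domain. Then $\omega_D(\partial D)>0$, and there is a bounded function which is harmonic in $D$, vanishes on $D^c$, and is positive on a set of positive measure.
\end{corollary}

\pf (i) Theorem \ref{t:cone} gives $\omega_D(\partial D)=0$, and Lemma \ref{l:basic}(ii) covers every $x$ when there are densities. Fix $x$ with $\P_x(X_{\tau_D}\in\partial D)=0$. The exit is then a jump almost surely, so the displayed formula is the L\'evy system formula.

Let $U_i:=\{y:{\rm dist}(y,D^c)>1/i\}$. By quasi left continuity, $\tau_{U_i}\uparrow\tau_D$ and $X_{\tau_{U_i}}\to X_{\tau_D}$ almost surely. If $\tau_{U_i}<\tau_D$ for all $i$, then $X_{\tau_D}\in\partial D$. So $\tau_{U_i}=\tau_D$ for large $i$ almost surely, and $u(x)=\E_x[u(X_{\tau_D})]$ by bounded convergence.

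(ii) Choose $w$ with $v:=Aw\ne0$. If $\sigma_A(\partial D)=0$, then $An=0$ and hence $v\cdot n=0$ a.e.\ on $\partial D$. This contradicts the divergence theorem, which gives $\int_{\partial D}(v\cdot x)(v\cdot n)\,d\sigma=|v|^2\,m(D)$ for the outer normal. So $\omega_D(\partial D)>0$ by Theorem \ref{t:levy}.

Let $u(x):=\P_x(X_{\tau_D-}=X_{\tau_D})$ on $D$ and $u:=0$ on $D^c$. By (\ref{e:nojump}), $\int_Du\,dx=\omega_D(\partial D)>0$. If $U$ has compact closure in $D$ and $\tau_U=\tau_D$, then the exit from $D$ is a jump. So $u$ is harmonic in $D$ by the strong Markov property. \qed

\section{Counterexamples}

In this section we show that the qualifications in our theorems are needed. For diffusions, the examples of \cite{CFK} and \cite{MM} show that Corollary \ref{c:ell} can fail for a particular radius. The first example does the same for Corollary \ref{c:jump}.

\begin{example}{\rm
Let $\alpha\in(1,2)$. Remove the jumps across the origin from the truncated $\alpha$-stable form on $\R$, that is, let
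$$
\EE(u,u):=\int\!\!\int_{\{xy>0,\ |x-y|<1\}}\frac{(u(x)-u(y))^2}{|x-y|^{1+\alpha}}\,dx\,dy,\qquad
\FF:=\{u\in C(\R)\cap L^2(\R):\EE(u,u)<\infty\}.
$$
By the Sobolev embedding on each half-line, $\|u\|_\infty\le c\|u\|$ and functions in $\FF$ vanish at infinity. So $(\EE,\FF)$ is a regular pure jump Dirichlet form, and $\{0\}$ has positive capacity.

The process therefore hits $0$ from a set of starting points of positive measure. It cannot jump onto or across $0$, so it gets there continuously from one side. By reflection symmetry and the Markov property at rational times, $\omega_{(0,1)}(\{0\})>0$. Since $(0,1)=\{f>1\}$ for $f(x)=(2-|2x-1|)^+$, the level $t=1$ is exceptional in Corollary \ref{c:jump}.
}\end{example}

\begin{example}{\rm
Let $X$ be the truncated $\alpha$-stable process in $\R^d$ with $\alpha\in(1,2)$, and let $D:=B(0,1)\setminus\{x_d=0\}$. The sets of zero capacity for $X$ are those of the symmetric $\alpha$-stable process (\cite[Section 2]{KS}). So the disc $B(0,1)\cap\{x_d=0\}$ has positive capacity, and $\omega_D(\partial D)>0$ although $A=0$. Every boundary point has an interior cone. Thus the exterior cones in Theorem \ref{t:cone} and Corollary \ref{c:millar}(i) cannot be replaced by interior ones.
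}\end{example}

\begin{example}{\rm
An $\alpha$-stable process on the line with $\alpha\in(1,2)$ and no negative jumps has no Gaussian part, yet it leaves every half-line $(t,\infty)$ at the point $t$. So symmetry cannot be dropped.

Finally, let $X=(W,0)$ in the plane, where $W$ is a linear Brownian motion, and let $D$ be a disc. From any given starting point the exit distribution consists of two atoms, while $\omega_D$ is equivalent to $n_1^2\,\sigma$. So, without transition densities, the average over the starting point cannot be dropped either.
}\end{example}

\end{document}
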